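\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\oW}{\overline{\mathcal W}}
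\newcommand{\bR}{\mathbf R}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\sS}{\mathsf S}
\newcommand{\sh}{\mathsf h}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Frac}{Frac}

\title{Harish-Chandra bimodules for quantized\\ affine Grassmannian slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Truncated shifted Yangians quantize slices in the affine Grassmannian, and in type A they include the central quotients of $U(\mathfrak{sl}_N)$. We study their Harish-Chandra bimodules in all simply-laced types, for all integral parameters. We classify the simple bimodules of arbitrary support by a correspondence of Robinson--Schensted type. For slices through the base point we single out the integrable bimodules, a class containing all the simple ones, and prove that their category is equivalent to the category of finite-dimensional representations of a truncation of the ordinary Yangian. As a corollary, Harish-Chandra bimodules for $\mathfrak{gl}_N$ with fixed integral central characters are equivalent to finite-dimensional modules over a parabolic W-algebra for $\mathfrak{gl}_{N^2}$.
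\end{abstract}

\section{Introduction}

In \cite{WWY} Webster, Weekes and Yacobi, extending work of Brundan and Kleshchev \cite{BK}, identify truncated shifted Yangians of type A with parabolic W-algebras. In particular, the central quotients of $U(\mathfrak{sl}_N)$ are truncated Yangians. The algebras $Y^\la_\mu(\bR)$ are defined for every simply-laced $\fg$, and they quantize the affine Grassmannian slices $\oW^\la_\mu$ \cite{KWWY,BFN2}. Outside type A there is in general no enveloping algebra from which to import results, and one would like to know how much of the representation theory of $\mathfrak{sl}_N$ survives. For category $\mathcal O$ this is answered in \cite{KTWWY2}. The aim of this paper is to answer it for Harish-Chandra bimodules.

These bimodules make sense for any quantized conical symplectic singularity \cite{Gi2,BPW}, but they are hard to classify. Losev \cite{Lo2} classified the simple ones of full support (excluding $E_8$ slices), and suggested that the general case should interpolate between his answer and the theory of finite-dimensional modules. For arbitrary support, answers are known for enveloping algebras \cite{BG} and for rational Cherednik algebras of type A \cite{Si}. We settle the problem for slices.

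Let $\bR,\bR'$ be integral sets of parameters of weights $\la,\la'$, and put $A=Y^\la_\mu(\bR)$ and $A'=Y^{\la'}_\mu(\bR')$. Write $\Irr_\nu(\bR)$ for the set of finite-dimensional simple $Y^\la_\nu(\bR)$-modules. Its cardinality is the multiplicity of the irreducible module $V_\nu$ in the $\fg$-module $V(\bR)$ attached to the product monomial crystal.

\begin{itheorem}[Section \ref{sec:A}]\label{thmA}
Let $\mu$ be dominant.
\begin{enumerate}
\item[(a)] Harish-Chandra $A$-$A'$-bimodules have finite length. The associated variety of a simple one is $\oW^\nu_\mu$ for some dominant $\nu\ge\mu$.
\item[(b)] The simple Harish-Chandra bimodules with associated variety $\oW^\nu_\mu$ are in bijection with $\Irr_\nu(\bR)\times\Irr_\nu(\bR')$.
\item[(c)] A simple Harish-Chandra bimodule is determined by its left and right annihilators. A pair of primitive ideals occurs in this way if and only if the two ideals have the same associated variety.
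\end{enumerate}
\end{itheorem}

We write $B(L,L')$ for the bimodule attached to $(L,L')$. When $\mu$ is zero or minuscule, the number of simple bimodules is therefore $\dim\Hom_\fg(V(\bR'),V(\bR))$. For $U(\mathfrak{sl}_N)$ at a regular central character this number is $N!$, and (c) is Joseph's interpretation of the Robinson--Schensted correspondence \cite{Jo}.

Our main result describes a category, and not only its simple objects. Take $\mu=0$, so that $A$ and $A'$ are quotients of the Yangian $Y$. This is a Hopf algebra with antipode $\sS$, and it has automorphisms $\tau_k$ shifting the spectral parameter. For $k\in\Z$ we let $Y$ act on an $A$-$A'$-bimodule $B$ by the \textbf{adjoint action of level $k$},
\[
\ad_k(y)\,b=\sum y_{(2)}\,b\,\tau_k(\sS^{-1}y_{(1)}).
\]
Let $B^{(k)}\subset B$ be the sum of the finite-dimensional submodules for this action. We call $B$ \textbf{integrable} if it is finitely generated and $B=\bigcup_kB^{(k)}$. This imitates the classical definition of a Harish-Chandra bimodule. The parameters $\bR'^\vee[k]$ in the next statement are the dual of $\bR'$, translated by $k$ (Section \ref{sec:notation}).

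\begin{itheorem}[Section \ref{sec:B}]\label{thmB}
Let $\mu=0$. Integrable bimodules are Harish-Chandra, and every simple Harish-Chandra bimodule is integrable. For all $k\gg0$ the functor $B\mapsto B^{(k)}$ is an equivalence
\[
\{\text{integrable $A$-$A'$-bimodules}\}\;\xrightarrow{\ \sim\ }\;
\{\text{finite-dimensional $Y_0^{\la+\la'^*}\big(\bR\cdot\bR'^\vee[k]\big)$-modules}\}.
\]
It sends $B(L,L')$ to the simple $Y$-module of highest weight $\psi^+_L(u)/\psi^-_{L'}(u-k)$, where $\psi^+$ and $\psi^-$ denote highest and lowest weights.
\end{itheorem}

Thus each simple Harish-Chandra bimodule is an increasing union of simple finite-dimensional Yangian modules with explicit Drinfeld polynomials. The characters of the latter are computed by Nakajima's algorithm \cite{Na}. Likewise, the two-sided ideals of $A$ are the submodules of the single finite-dimensional module $A^{(k)}$. Combining Theorem \ref{thmB} with the quantum Mirkovi\'c--Vybornov isomorphism gives a statement in classical Lie theory.

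\begin{icorollary}[Section \ref{sec:C}]\label{corC}
Fix two integral central characters of $\mathfrak{gl}_N$, $N\geq2$. The category of Harish-Chandra bimodules with these left and right central characters is equivalent to the category of finite-dimensional modules over a central quotient of a parabolic W-algebra for $\mathfrak{gl}_{N^2}$, with nilpotent of Jordan type $(N^N)$.
\end{icorollary}

\begin{remark}\hfill
\begin{enumerate}
\item In type A, exact functors from category $\mathcal O$ or from Harish-Chandra bimodules to modules over graded Hecke algebras and Yangians appear in \cite{AS,Ar,CW}. They rely on Schur--Weyl duality. Our functor is closer in spirit to the locally finite part of a quantum group \cite{JL}, and the limit $k\to\infty$ to the asymptotic modules of \cite{HJ}.
\item The picture behind Theorem \ref{thmB} is that $\oW^\la_0$ is an affine open subset of a Schubert variety, and that $B^{(k)}$ should be the space of sections of an extension of $B$, twisted by $\mathcal O(k)$. The proof does not use this picture.
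\item We treat only integral parameters. Except in the setting of Corollary \ref{corC}, we do not claim that integrable bimodules are closed under extensions among all Harish-Chandra bimodules.
\end{enumerate}
\end{remark}

To prove Theorem \ref{thmA}, we turn the Hamiltonian reduction of Kamnitzer, Pham and Weekes \cite{KPW} into an algebraic substitute for Losev's restriction functors \cite{Lo1}. This bounds the number of simple bimodules, and we construct enough of them from highest weight elements. To prove Theorem \ref{thmB}, we show that the coproduct for truncations \cite{KLLPW} is a flat localization once the two sets of parameters are far apart (Theorem \ref{thm:loc}); compare Hilburn's conjecture \cite[Conjecture 1.6]{KPW}. The tools are translation bimodules, used as in \cite{BPW}, and Gelfand--Tsetlin weights, used as in \cite{FO,Web}.

\subsection{Notation}\label{sec:notation}

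Throughout, $\fg$ is a simply-laced simple Lie algebra over $\C$, with Dynkin diagram $I$ and Coxeter number $\sh$. We identify weights and coweights using the form with $(\al_i,\al_i)=2$, and write $\mu_i=(\mu,\al_i)$, $\mu^*=-w_0\mu$ and $\al_{i^*}=\al_i^*$. Fix an orientation of $I$ and a bipartition $\epsilon\colon I\to\{0,1\}$.

A \textbf{set of parameters} of dominant weight $\la$ is a tuple $\bR=(R_i(u))_{i\in I}$ of monic polynomials of degrees $\la_i$. It is \textbf{integral} if the roots of $R_i$ lie in $\epsilon_i/2+\Z$. Sets of parameters are multiplied componentwise, and
\[
\bR[c]=(R_i(u-c))_i,\qquad \bR^\vee=(R_{i^*}(u-\sh/2))_i .
\]
If $\bR$ is integral then so is $\bR^\vee$, because $\epsilon_{i^*}\equiv\epsilon_i+\sh\pmod 2$.

\subsection{Paths}

A weight $\mu$ is \textbf{almost dominant} if $(\mu,\beta)\ge-1$ for all positive roots $\beta$. For such $\mu$, a node $i$ is \textbf{admissible} if $\mu$ is dominant or $\mu_i=-1$. Then $\mu+\al_i$ is almost dominant too. A \textbf{path} is a sequence of such steps.

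Suppose that $\nu\geq\mu$ is dominant. If $\mu_i=-1$ then $(\nu-\mu,\al_i)>0$, so $s_i\mu=\mu+\al_i\le\nu$. It follows that there is a path from $\mu$ to $\nu$, and that $\mu$ is a weight of $V_\nu$.

\section{The Yangian side}

In this section we collect the results that we use from the literature, and add two lemmas.

\subsection{Shifted Yangians}

Let $Y_\mu$ be the shifted Yangian, presented as in \cite[Section 3.1]{KPW}, and let $Y=Y_0$. It is generated by the coefficients of
\[
E_i(u)=\sum_{r>0}E_i^{(r)}u^{-r},\qquad F_i(u)=\sum_{r>0}F_i^{(r)}u^{-r},\qquad H_i(u)=u^{\mu_i}+h_iu^{\mu_i-1}+\cdots,
\]
and $\ad h_i$ acts by $(\al_i,\beta)$ on elements of weight $\beta$. These three families generate subalgebras $Y^>,Y^<,Y^=$, which give a triangular decomposition. The first two do not depend on $\mu$. We put $Y^\ge=Y^=Y^>$ and $Y^\le=Y^<Y^=$, and write $\langle f\rangle$ for the part of a series $f$ involving negative powers of $u$.

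We need three kinds of maps. The automorphism $\tau_c$ of $Y_\mu$ replaces $u$ by $u-c$. For a tuple $\chi$ of rational functions with $\chi_i(\infty)=1$, the automorphism $m_\chi$ of $Y^\ge$ fixes $Y^>$ and multiplies $H_i(u)$ by $\chi_i(u)$. For dominant $\zeta$, the injective shift map $\iota^+_{\zeta,c}\colon Y_\mu\to Y_{\mu-\zeta}$ is given by
\[
E_i(u)\mapsto\langle(u-c)^{\zeta_i}E_i(u)\rangle,\qquad H_i(u)\mapsto(u-c)^{\zeta_i}H_i(u),\qquad F_i(u)\mapsto F_i(u),
\]
and $\iota^-_{\zeta,c}$ is defined with $E$ and $F$ exchanged.

There are coproducts $\Delta\colon Y_{\mu+\mu'}\to Y_\mu\otimes Y_{\mu'}$ \cite{FKPRW}. By \cite[Lemma 2.5]{HZ} and its proof, $h_i$ is primitive, $\Delta(E_i^{(r)})=E_i^{(r)}\otimes1$ for $r\le-\mu_i$, and
\begin{equation}\label{eq:est}
\begin{aligned}
\Delta E_i(u)&\equiv E_i(u)\otimes1+\langle H_i(u)\otimes E_i(u)\rangle&&\bmod\ \textstyle\sum_{\beta>0}Y^\le_{-\beta}\otimes Y^\ge_{\beta+\al_i},\\
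\Delta F_i(u)&\equiv 1\otimes F_i(u)+\langle F_i(u)\otimes H_i(u)\rangle&&\bmod\ \textstyle\sum_{\beta>0}Y^\le_{-\beta-\al_i}\otimes Y^\ge_{\beta},\\
\Delta H_i(u)&\equiv H_i(u)\otimes H_i(u)&&\bmod\ \textstyle\sum_{\beta>0}Y^\le_{-\beta}\otimes Y^\ge_{\beta}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:compat}
All the coproducts satisfy
\begin{enumerate}
\item[(a)] $(\iota^+_{\zeta,c}\otimes\iota^-_{\zeta',c})\Delta=\Delta\,\iota^+_{\zeta,c}\,\iota^-_{\zeta',c}$,
\item[(b)] $(\tau_c\otimes\tau_c)\Delta=\Delta\tau_c$,
\item[(c)] $(1\otimes m_\chi)\Delta=\Delta m_\chi$ on $Y^\ge$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $c=0$, (a) is \cite[Theorem 4.12]{FKPRW}. If $\mu,\mu'$ are antidominant, then $Y_{\mu+\mu'}$ is generated by $E_i^{(1)},F_i^{(1)}$ and the first two coefficients of the normalized series $\log H_i(u)$. On these, (b) is read off from \cite[Theorem 4.8]{FKPRW}. Since $\tau_c\iota^\pm_{\zeta,0}=\iota^\pm_{\zeta,-c}\tau_c$, we get (a) for antidominant $\mu,\mu'$. For general $\mu,\mu'$, compose (a) with shift maps at $0$ that land in the antidominant range. They are injective and commute with all shift maps, so (a) holds in general. Then (b) follows by composing with the same maps. Finally, on $Y^\ge$ we have $\iota^-_{\varpi_i,c}=\iota^-_{\varpi_i,0}m_\chi$ with $\chi_j=(1-c/u)^{\delta_{ij}}$. This gives (c) for these $\chi$, and they generate the group of all $\chi$.
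\end{proof}

For a rational weight $\xi$, let $\cF^\xi$ be the filtration of $Y_\mu$ in which the PBW generators have degrees
\[
\deg E_\beta^{(r)}=r+(\xi,\beta),\qquad \deg F_\beta^{(r)}=r+(\mu-\xi,\beta),
\]
and the coefficient of $u^{\mu_i-r}$ in $H_i(u)$ has degree $r$. Changing $\xi$ shifts degrees by a linear function of the weight. Commutators lower degree by $1$, and $\gr Y_\mu=\C[\mathcal W_\mu]$ is a polynomial ring. The coproduct is filtered from $\cF^\xi$ to $\cF^\xi\otimes\cF^{\xi-\mu}$, and its associated graded is the comorphism of the multiplication map of slices \cite[Section 5]{FKPRW}, \cite[Theorem 1.3]{KPW}. We call $\cF^\xi$ \textbf{positive} if all the generators have positive degree; its pieces are then finite-dimensional. For example, $\cF^{\mu/2}$ is positive if $\mu$ is almost dominant, and $\cF^0$ is positive if $\mu$ is dominant.

\subsection{Truncations}\label{sec:trunc}

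Write $\la-\mu=\sum m_i\al_i$ with $m_i\geq0$. Let $\Omega$ be a set with $m_i$ elements of colour $i$, and $\fS=\prod S_{m_i}$ its group of colour-preserving permutations. Let $\DD=\C(w_a:a\in\Omega)\rtimes\Z^\Omega$, where $d_aw_b=(w_b+\delta_{ab})d_a$. For $S\subset\Omega$, let $e_S\in\Z^\Omega$ be its indicator vector and $d_S=\prod_{a\in S}d_a$. The \textbf{type} of $S$ is the sum of the simple roots given by its colours. Define
\begin{equation}\label{eq:mono}
E_S=\frac{\prod_{b\to a}(w_a-w_b-\frac12)}{\prod_{a\approx b}(w_a-w_b)}\,d_S^{-1},\qquad
F_S=\prod_{a\in S}R_a(w_a+1)\,\frac{\prod_{a\to b}(w_a-w_b+\frac12)}{\prod_{a\approx b}(w_a-w_b)}\,d_S .
\end{equation}
In both fractions $a\in S$ and $b\notin S$. The symbol $a\approx b$ means that the colours agree, while arrows and $R_a$ refer to the colours. Put $W_i(u)=\prod(u-w_a)$, the product over $a$ of colour $i$. The \textbf{truncated shifted Yangian} $Y^\la_\mu(\bR)$ is the image of the homomorphism $\Phi\colon Y_\mu\to\DD$ given by
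\begin{gather*}
E_i(u)\mapsto-\sum_a\frac1{u-w_a}E_{\{a\}},\qquad F_i(u)\mapsto\sum_a\frac1{u-w_a-1}F_{\{a\}},\\
H_i(u)\mapsto R_i(u)\frac{\prod_{j\sim i}W_j(u-\frac12)}{W_i(u)W_i(u-1)},
\end{gather*}
where the sums run over $a$ of colour $i$. This is the map of \cite[Appendix B]{BFN2}, with the $d_a$ rescaled so that $\bR$ appears in $F_S$. We set $Y^\la_\mu(\bR)=0$ if $\mu\not\le\la$. The formula for $H_i(u)$ lifts $W_i(u)$ to a series in $Y^=((u^{-1}))$ with leading term $u^{m_i}$, and by \cite{GKLO} (see also \cite[Section 4.1]{KTWWY2})
\begin{equation}\label{eq:WE}
[W_i(u),E_i^{(1)}]=-W_i(u)E_i(u)\quad\text{in }Y_\mu .
\end{equation}

By \cite[Appendices A, B]{BFN2} and \cite{Wee}, $A=Y^\la_\mu(\bR)$ is a quantized Coulomb branch as a filtered algebra. This gives the following facts, which also hold when the roots of $\bR$ are indeterminates.
\begin{enumerate}
\item[(Y1)] The algebra $\gr A$ is the domain $\C[\oW^\la_\mu]$. The image of $Y^=$ is $\Gamma=\C[w]^\fS$, filtered by polynomial degree.
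\item[(Y2)] $A$ contains the $\fS$-invariant sums $\sum_Sf_SE_S$ and $\sum_Sf_SF_S$, taken over subsets of a fixed type $\beta$, with $f_S\in\C[w]$. If $\mu=0$, their $\cF^0$-degree is at most $\deg f_S+\frac12(\beta,\beta)$.
\item[(Y3)] $\Gamma\setminus\{0\}$ is an Ore set in $A$, and the localization is the simple ring $\DD^\fS$. So every nonzero ideal of $A$ meets $\Gamma\setminus\{0\}$.
\end{enumerate}
The anti-involution $\omega$ of $Y_\mu$ that fixes $H_i(u)$ and exchanges $E_i(u)$ with $F_i(u)$ preserves $\ker\Phi$. Indeed, it is induced by the anti-involution $w_a\mapsto w_a$, $-E_{\{a\}}\leftrightarrow F_{\{a\}}$ of $\DD$, which is transposition conjugated by a product of gamma functions.

\begin{theorem}[{\cite[Theorem 2]{KLLPW}}]\label{thm:KLLPW}
If $\mu$ is a weight of $V_\la$ and $\mu'$ is a weight of $V_{\la'}$, then $\Delta$ descends to a map $Y^{\la+\la'}_{\mu+\mu'}(\bR\bR')\to Y^\la_\mu(\bR)\otimes Y^{\la'}_{\mu'}(\bR')$.
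\end{theorem}

By \eqref{eq:est}, the component of $\Delta W_i(u)$ of weight $(0,0)$ is $W_i(u)\otimes W_i(u)$. So this map preserves degrees on $\Gamma$, and it is injective by (Y3).

\subsection{Highest weights}\label{sec:hw}

Let $M(\psi)$ and $L(\psi)$ be the Verma and simple $Y_\mu$-modules on whose highest weight vector $H_i(u)$ acts by $\psi_i(u)$. For a rational function $f$ with real zeros and poles, let $n_f(t)$ be the number of zeros $\le t$ minus the number of poles $\le t$. Assume that $\bR$ is integral.
\begin{enumerate}
\item[(H1)] The highest weights of $Y^\la_\mu(\bR)$ are the elements of weight $\mu$ in the product monomial crystal $\cB(\bR)$. At each of them the roots of $W_i(u)$ lie in $\epsilon_i/2+\Z$ \cite[Corollary 5.22]{KTWWY2}. This is the crystal of a $\fg$-module $V(\bR)\supset V_\la$ \cite[Theorem 2.2]{KTWWY1}.
\item[(H2)] If the zeros and poles of each $\psi_i$ lie in one coset of $\Z$ in $\mathbb R$, then $L(\psi)$ is finite-dimensional if and only if $n_{\psi_i}\ge0$ for all $i$. The elements of $\cB(\bR)$ with this property are its highest weight elements \cite[Theorem 1.4, Lemma 2.5]{KTWWY1}. Hence $|\Irr_\nu(\bR)|=[V(\bR):V_\nu]$.
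\item[(H3)] If $R_i=(u+\epsilon_i/2)^{\la_i}$ then $V(\bR)=V_\la$. For $k\gg0$ we have $V(\bR\cdot\bR'[k])\cong V(\bR)\otimes V(\bR')$. See \cite[Proposition 2.8 and the proof of Proposition 2.6]{KTWWY1}.
\end{enumerate}

Let $L\in\Irr_\nu(\bR)$. It is both a highest and a lowest weight module, with highest weight $\psi^+_L$ and lowest weight $\psi^-_L$. The generators shift eigenvalues of $\Gamma$ by integers, so the roots of $W_i(u)$ lie in $\epsilon_i/2+\Z$ on all of $L$. There is an automorphism of $Y_\nu$ which, up to signs, replaces $u$ by $-u$ and exchanges $E$ with $F$. Applying (H2) to $L$ and to its twist by this automorphism gives
\begin{equation}\label{eq:n}
n_{\psi^+_{L,i}}\ge0,\qquad n_{\psi^-_{L,i}}\le\nu_i .
\end{equation}

\subsection{Inverting a generator}

Fix $i$ and put $x=E_i^{(1)}$. The algebra $D=D_i=Y^0_{-\al_i}$ is $\C\langle w,x^{\pm1}\rangle$ with $[w,x]=x$. It is simple with centre $\C$, and $\tau_k$ acts on it by $z\mapsto x^{-k}zx^k$. By \cite[Theorems 1.2 and 1.4]{KPW}, the coproduct and the multiplication map give isomorphisms
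\begin{equation}\label{eq:KPW}
Y_\mu[x^{-1}]\cong D\otimes Y_{\mu+\al_i},\qquad
\oW^\nu_\mu\cap\{x\ne0\}\cong\oW^0_{-\al_i}\times\oW^\nu_{\mu+\al_i}.
\end{equation}
The first identifies $\cF^\xi$ with $\cF^\xi\otimes\cF^{\xi+\al_i}$, since its associated graded is injective. In \cite{KPW} the version for truncations is proved in type A, and conditionally in general. Theorem \ref{thm:KLLPW} does not apply directly, because $-\al_i$ is not a weight of $V_0$, so we give an argument.

\begin{lemma}\label{lem:trunc}
If $\mu+\al_i$ is almost dominant, then $Y^\la_\mu(\bR)[x^{-1}]\cong D\otimes Y^\la_{\mu+\al_i}(\bR)$ via \eqref{eq:KPW}.
\end{lemma}
\begin{proof}
If $m_i=0$, both sides vanish. Otherwise let $\Psi\colon Y_\mu\to D\otimes Y^\la_{\mu+\al_i}(\bR)$ be induced by $\Delta$. We must show that $\ker\Psi=\ker\Phi$. Let $Z$ be the image of $(\Phi,\Psi)$, put $c=\epsilon_i/2$, and let $Z'\subset Z$ be the image of $\iota=\iota^+_{\varpi_i,c}$.

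Up to rescaling the $d_a$, the map $\Phi\iota$ defines the truncation $Y^{\la+\varpi_i}_{\mu+\varpi_i}$ in which $R_i$ has the extra root $c$. By Lemma \ref{lem:compat}(a), $\Psi\iota$ is the coproduct into $Y^{\varpi_i}_{\varpi_i-\al_i}\otimes Y^\la_{\mu+\al_i}(\bR)$, followed by the inclusion of the first factor into $D$. Theorem \ref{thm:KLLPW} applies to this coproduct. So $Z'$ is isomorphic to the truncation just named, and both projections of $Z$ are injective on $Z'$.

In particular $W_i(u)$ is a polynomial with coefficients in $Z'$, and $W_i(u)E_i(u)$ is a polynomial by \eqref{eq:WE}. Write $W_i(u)=W_i(c)+(u-c)\widetilde W(u)$ and take the coefficient of $u^{-1}$ in $W_i(u)E_i(u)$. This shows that $W_i(c)\,x\in Z'$. By (Y3) for $Z'$, the elements $y\in Z$ such that $\gamma y\in Z'$ for some nonzero $\gamma\in\Gamma$ form a subalgebra. It contains $Z'$ and $x$, so it is $Z$. Both projections take values in domains, hence both are injective on $Z$.
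\end{proof}

\section{Around Harish-Chandra bimodules}

In this section and the next, $\mu$ is almost dominant, $\bR$ and $\bR'$ are integral, $A=Y^\la_\mu(\bR)$ and $A'=Y^{\la'}_\mu(\bR')$. We regard $A$-$A'$-bimodules as $Y_\mu$-bimodules, so that commutators $[y,b]$ make sense.

\begin{definition}
An $A$-$A'$-bimodule $B$ is \textbf{Harish-Chandra} if it is the sum of its generalized weight spaces for the operators $\ad h_i$, and there are finitely many generalized weight vectors $b_q$ and real numbers $e_q$ such that the filtration $\cF_nB=\sum_qb_q\,\cF^\xi_{n-e_q}Y_\mu$ is exhaustive and satisfies
\begin{equation}\label{eq:good}
[\cF^\xi_pY_\mu,\cF_nB]\subset\cF_{p+n-1}B .
\end{equation}
\end{definition}

The definition does not depend on $\xi$, as one sees by shifting the $e_q$ by a linear function of the weight. If $\cF^\xi$ is positive then the conditions on weights can be dropped, since $\ad h_i$ preserves the finite-dimensional spaces $\cF_nB$. For dominant $\mu$ and $\xi=0$ we therefore recover the usual definition \cite{BPW,Lo2}.

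Using a positive filtration, we see that $B$ is finitely generated on each side and that its subquotients are Harish-Chandra. The \textbf{associated variety} $\cV(B)$ is the support of $\gr B$. It is a closed Poisson subvariety of $\oW^\la_\mu$, and it is also the associated variety of the left and of the right annihilator of $B$. For dominant $\mu$ it is a union of subvarieties $\oW^\nu_\mu$ with $\nu$ dominant, as these are the closures of the symplectic leaves \cite[Theorem 2.5]{KWWY}.

\subsection{Reduction}

\begin{proposition}\label{prop:red}
Let $B$ be Harish-Chandra, let $i$ be admissible, and put $x=E_i^{(1)}$. Then $\ad x$ is locally nilpotent on $B$, so that $B[x^{-1}]$ is a bimodule over $D\otimes Y_{\mu+\al_i}$. The operator $\ad w$ is locally finite on the centralizer $C$ of $x$ in $B[x^{-1}]$. Let $B_\dagger\subset C$ be the sum of its generalized eigenspaces with eigenvalue of real part in $[0,1)$.
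\begin{enumerate}
\item[(a)] $B_\dagger$ is a Harish-Chandra $Y^\la_{\mu+\al_i}(\bR)$-$Y^{\la'}_{\mu+\al_i}(\bR')$-bimodule, and the multiplication $B_\dagger\otimes D\to B[x^{-1}]$ is bijective. In particular $B\mapsto B_\dagger$ is exact.
\item[(b)] For dominant $\nu\ge\mu+\al_i$, we have $\oW^\nu_\mu\subset\cV(B)$ if and only if $\oW^\nu_{\mu+\al_i}\subset\cV(B_\dagger)$.
\item[(c)] If $B_\dagger=0$ for every admissible $i$, then $B$ is finite-dimensional, and it is zero unless $\mu$ is dominant.
\item[(d)] If $B$ is simple and $B_\dagger\neq0$, then $B_\dagger$ is simple, $\ad w$ acts on it by a scalar, and $B$ is the unique simple $Y_\mu$-sub-bimodule of $B[x^{-1}]$.
\end{enumerate}
\end{proposition}
\begin{proof}
There is a positive filtration with $\deg x\le1$: take $\cF^0$ if $\mu$ is dominant, and $\cF^{\mu/2}$ if $\mu_i=-1$. Then $\ad x$ preserves the finite-dimensional spaces $\cF_nB$ and raises weights, so it is locally nilpotent. The same holds on $Y_\mu$. Hence the left and right localizations of $B$ agree.

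Now take $\xi=-\al_i/2$ if $\mu$ is dominant, and $\xi=\mu/2-\al_i/4$ if $\mu_i=-1$. In both cases $\deg x=0$, $\deg w=1$ and $\xi+\al_i=s_i\xi$. Moreover $s_i\xi$ and $\mu-\xi$ pair to at least $-\frac34$ with every positive root. So the filtration $\cF^{\xi+\al_i}$ on $Y_{\mu+\al_i}$ is positive.

Filter $B[x^{-1}]$ by $\cF_n=\bigcup_j(\cF_nB)x^{-j}$. Its associated graded is the localization of $\gr B$ at $x$. The finite sum $x^{-1}b=\sum_j(-\ad x)^j(b)\,x^{-j-1}$ shows that $x^{-1}$ preserves $\cF_n$ from the left as well, and so \eqref{eq:good} holds for $Y_\mu[x^{-1}]$.

The operator $\nabla(b)=xbx^{-1}-b$ is locally nilpotent and lowers the filtration by $1$. It satisfies $\nabla^j(cw^j)=(-1)^jj!\,c$ for $c\in C$. Induction on the order of nilpotence gives
\[
\cF_n=\bigoplus_{j\ge0}(\cF_{n-j}C)\,w^j .
\]
The components of the $b_q$ in this decomposition generate the filtration of $C$ over $\C[x^{\pm1}]\otimes Y_{\mu+\al_i}$. By positivity, each $\cF_nC$ is a finitely generated $\C[x^{\pm1}]$-module. As $x$ has nonzero weight, the generalized weight spaces of $\cF_nC$ are finite-dimensional. They are stable under $\ad w$, which is therefore locally finite. Multiplication by $x$ shifts its eigenvalues by $1$. Thus $B[x^{-1}]=B_\dagger\otimes D$ as filtered spaces, and the filtration on $B_\dagger$ is finitely generated and satisfies \eqref{eq:good}. Together with Lemma \ref{lem:trunc} this proves (a). Part (b) follows by taking associated graded modules and using \eqref{eq:KPW} and the irreducibility of $\oW^\nu_\mu$.

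For (c), note that $B_\dagger=0$ means that a power of $x$ kills $B$. If $\mu_i=-1$ then $[x,F_i^{(1)}]=1$, which forces $B=0$. If $\mu$ is dominant, then (b) shows that $\cV(B)$ contains no $\oW^\nu_\mu$ with $\nu>\mu$, so it is at most a point.

In (d), $B$ embeds in $B[x^{-1}]$, and every nonzero $Y_\mu$-sub-bimodule of $B[x^{-1}]$ meets $B$. So $B$ is the unique simple one, and $B[x^{-1}]$ is simple over $D\otimes Y_{\mu+\al_i}$. By (a), $B_\dagger$ has no proper nonzero $\ad w$-stable sub-bimodule. Applying this to an eigenspace of $\ad w$ completes the proof.
\end{proof}

In particular, if $B$ is simple then there is a path from $\mu$ to a dominant weight $\nu$ along which the iterated reduction of $B$ is simple and finite-dimensional. It is then $\Hom_\C(L',L)$, with $L\in\Irr_\nu(\bR)$ and $L'\in\Irr_\nu(\bR')$.

\begin{proposition}\label{prop:length}
Harish-Chandra bimodules have finite length.
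\end{proposition}
\begin{proof}
They are Noetherian, so consider a descending chain $B_1\supset B_2\supset\cdots$. By downward induction on $\mu$, the chain stabilizes after each admissible reduction. By Proposition \ref{prop:red}(c), we may assume that $\mu$ is dominant and that all $B_1/B_n$ are finite-dimensional.

There are finitely many simple finite-dimensional $A$-modules. So all but finitely many weight spaces of $A$ kill every finite-dimensional module. Let $J$ be the ideal that these weight spaces generate. Every function of nonzero weight is nilpotent in $\gr(A/J)$, and the torus has only one fixed point in $\oW^\la_\mu$. Hence $J$ has finite codimension. All the $B_n$ contain $JB_1$, which has finite codimension in $B_1$, so the chain stabilizes.
\end{proof}

\section{Proof of Theorem \ref{thmA}: The simple bimodules}\label{sec:A}

\subsection{Highest weight elements}

An element $b$ of a $Y_\mu$-bimodule is \textbf{semi-invariant of level $k$} if $yb=b\,\tau_k(y)$ for all $y\in Y^>$. It has \textbf{highest weight} $\chi$ if $yb=b\,\tau_km_\chi(y)$ for all $y\in Y^\ge$. If $N$ is a $Y_{\mu+\al_i}$-bimodule, then $D_i\otimes N$ is a $Y_\mu$-bimodule via $\Delta$.

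\begin{lemma}\label{lem:semi}
The map $b'\mapsto x^k\otimes b'$ is a bijection between the semi-invariants of level $k$ in $N$ and in $D_i\otimes N$. If $b'$ has highest weight $\chi$, then so does $x^k\otimes b'$.
\end{lemma}
\begin{proof}
Since $zx^k=x^k\tau_k(z)$ for $z\in D$, the last claim follows from Lemma \ref{lem:compat}(b),(c).

Let $b\in D\otimes N$ be semi-invariant. We have $\Delta E_i^{(1)}=x\otimes1$ and $\Delta E_i^{(2)}=wx\otimes1$. So $bx^{-k}$ commutes with $D$, and $b=x^k\otimes b'$. By Lemma \ref{lem:compat}(b), such an element is semi-invariant if and only if $zb'=b'\tau_k(z)$ for all $z=(\ell\otimes1)\Delta(y)$, with $y\in Y^>$ and $\ell$ a linear form on $D$. These $z$ lie in $Y^>$, because they are fixed by every $m_\chi$. The image of $H_j(u)$ in $D$ is $((u-w)(u-w-1))^{-1}$, $u-w-\frac12$ or $1$. In each case \eqref{eq:est} shows that the $z$ span a space containing every $E_j^{(r)}$. So the condition says exactly that $b'$ is semi-invariant.
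\end{proof}

Fix a path $i_1,\dots,i_m$ from $\mu$ to a dominant weight $\nu$. For $L\in\Irr_\nu(\bR)$ and $L'\in\Irr_\nu(\bR')$ put
\[
\cM(L,L')=D_{i_1}\otimes\big(\cdots\otimes\big(D_{i_m}\otimes\Hom_\C(L',L)\big)\big),\qquad
\chi_k(u)=\frac{\psi^+_L(u)}{\psi^-_{L'}(u-k)} .
\]
By Lemma \ref{lem:trunc}, $\cM(L,L')$ is an $A$-$A'$-bimodule.

\begin{lemma}\label{lem:line}
For $k\gg0$, the semi-invariants of level $k$ in $\cM(L,L')$ form a line $\C b_k$. The element $b_k$ has highest weight $\chi_k$, and the $Y$-module $L(\chi_k)$ is finite-dimensional.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:semi} we may assume that $\mu=\nu$. The series $E_j(u)$ act on $L$ and $L'$ by rational functions vanishing at infinity. For $k\gg0$ the two sides of $E_j(u)b=bE_j(u-k)$ have no common pole, so both vanish. Thus $b$ factors through the lowest weight quotient of $L'$ and lands in the highest weight line of $L$. Such maps form a line, of highest weight $\chi_k$.

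For the last claim, $n_{\chi_{k,i}}(t)=n_{\psi^+_{L,i}}(t)-n_{\psi^-_{L',i}}(t-k)$. When $k\gg0$, for every $t$ either the first term equals $\nu_i$ or the second is zero. So the difference is non-negative by \eqref{eq:n}, and (H2) applies.
\end{proof}

For a $Y$-module $V$, let $P_k(V)=Y_\mu\otimes V$. The algebra $Y_\mu$ acts on the left through $(\tau_k\otimes1)\Delta\colon Y_\mu\to Y_\mu\otimes Y$, and on the right by multiplication on the first factor.

\begin{lemma}\label{lem:P}\hfill
\begin{enumerate}
\item[(a)] If $\dim V<\infty$, then every $A$-$A'$-bimodule quotient of $P_k(V)$ is Harish-Chandra.
\item[(b)] Let $V_0$ be a weight space of $V$ that is killed by all $E_j^{(r)}$ and generates $V$. Then $1\otimes V_0$ consists of semi-invariants of level $k$, and it generates $P_k(V)$.
\item[(c)] $P_k(M(\chi))$ is the universal bimodule generated by an element of level $k$ and highest weight $\chi$.
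\end{enumerate}
\end{lemma}
\begin{proof}
The coproduct is filtered from $\cF^\mu$ to $\cF^\mu\otimes\cF^0$, and $\cF^0_0Y=\C$. By \eqref{eq:est}, applying the counit to the second factor of $\Delta(y)$ returns $y$. So $(\tau_k\otimes1)\Delta(y)-y\otimes1\in\cF^\mu_{n-1}Y_\mu\otimes Y$ for $y\in\cF^\mu_nY_\mu$. Hence the filtration $\cF^\mu_nY_\mu\otimes V$ satisfies \eqref{eq:good}, which proves (a).

The first claim of (b) is immediate from \eqref{eq:est}. The same formulas give $f\cdot(1\otimes v)\equiv1\otimes fv$ for homogeneous $f\in Y^<$ and $v$, modulo terms whose second factor has higher weight. The second claim follows by descending induction on the weight. By the triangular decomposition, the universal bimodule in (c) is $Y^<\otimes Y_\mu$ as a right module. It maps to $P_k(M(\chi))$ by \eqref{eq:est}, and the congruence shows that this map is unitriangular.
\end{proof}

\begin{proposition}\label{prop:exist}
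For $k\gg0$, the sub-bimodule of $\cM(L,L')$ generated by $b_k$ is a quotient of $P_k(L(\chi_k))$. Consequently $\cM(L,L')$ contains a simple Harish-Chandra bimodule $B(L,L')$, whose reduction along the path is $\Hom_\C(L',L)$.
\end{proposition}
\begin{proof}
Let $f\colon P_k(M(\chi_k))\to\cM(L,L')$ be the map given by $b_k$. Let $N$ be the largest submodule of $M(\chi_k)$ with $f(P_k(N))=0$. Suppose that $M(\chi_k)/N$ has a proper nonzero submodule, and let $V_0$ be a maximal weight space of that submodule. Then $f(1\otimes V_0)$ consists of semi-invariants of level $k$ whose weight differs from that of $b_k$. So it is zero, by Lemma \ref{lem:line}. By Lemma \ref{lem:P}(b), $f$ kills $P_k(YV_0)$, which contradicts the choice of $N$. Hence $M(\chi_k)/N=L(\chi_k)$.

By Lemma \ref{lem:P}(a) the image of $f$ is Harish-Chandra, and by Proposition \ref{prop:length} it has a simple sub-bimodule. Finally, if $B\neq0$ is a Harish-Chandra sub-bimodule of $D\otimes N'$, then $B[x^{-1}]=D\otimes N''$ for a nonzero sub-bimodule $N''\subset N'$, and $B_\dagger=N''$. Iterating this gives the last assertion.
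\end{proof}

\subsection{Integrality}

It remains to control the scalar in Proposition \ref{prop:red}(d). Let $\sigma_j\in A$ be the sum of $w_a-\epsilon_j/2$ over all $a$ of colour $j$, and define $\sigma_j'\in A'$ in the same way. Both are the image of one linear combination of the $h_i$, plus constants.

\begin{lemma}\label{lem:int}
If $B$ is a simple Harish-Chandra bimodule, then the operators $b\mapsto\sigma_jb-b\sigma_j'$ have integer eigenvalues on $B$.
\end{lemma}
\begin{proof}
Choose a path to some $\nu$ along which $B$ reduces to $\Hom_\C(L',L)$. Let $\bR_0$ be the parameters of weight $\nu$ with $V(\bR_0)=V_\nu$ given by (H3), and put $A_0=Y^\nu_\mu(\bR_0)$.

We claim that $A_0$ is simple. If $J$ is a maximal ideal, then $A_0/J$ is a simple Harish-Chandra bimodule. It reduces along some path to a nonzero finite-dimensional bimodule, and by (H2) this path ends at $\nu$. By Proposition \ref{prop:red}(b), $\cV(A_0/J)=\oW^\nu_\mu$. Since $\gr A_0$ is a domain, $J=0$.

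Let $L_0$ be the one-dimensional module over $Y^\nu_\nu(\bR_0)=\C$. Use the first path to define the $A'$-$A_0$-bimodule $B_1=B(L',L_0)$. Localization at $x$ commutes with tensor products, and $\Hom(L',L)\otimes_{Y_\nu}\Hom(L_0,L')\ne0$. By induction along the path, $N=B\otimes_{A'}B_1$ is nonzero.

The bimodule $N$ is finitely generated on both sides and faithful over $A_0$. So $A_0$ embeds into a finite sum of copies of $N$, and $N$ is not a torsion $A_0$-module. Its trace ideal is then nonzero, hence equal to $A_0$. Therefore $N\otimes_{A_0}M_0\ne0$ for every nonzero module $M_0$. Take $M_0$ to be a highest weight module. One exists by (H1), because $\mu$ is a weight of $V_\nu$.

The modules $M=B_1\otimes_{A_0}M_0$ and $B\otimes_{A'}M$ are both nonzero. Each has finite-dimensional generalized weight spaces, with weights bounded above and contained in one coset of the root lattice. So each contains a highest weight vector. By (H1), the $\sigma'_j$ have integer eigenvalues on the first module, and the $\sigma_j$ on the second. The weights of $B$ also lie in one coset, and the lemma follows.
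\end{proof}

Let $B$ be simple, with $B_\dagger\ne0$. Under \eqref{eq:KPW} we have $\sigma_i\mapsto(w-\epsilon_i/2)\otimes1+1\otimes\sigma_i$, and similarly for $\sigma'_i$. Applying Lemma \ref{lem:int} to $B$ and to $B_\dagger$ shows that $\ad w$ acts on $B_\dagger$ by an integer, hence by zero. So
\begin{equation}\label{eq:recover}
B[x^{-1}]\cong D\otimes B_\dagger\quad\text{as bimodules.}
\end{equation}

\subsection{Completing the proof}

Now let $\mu$ be dominant, and fix a path to each dominant $\nu\ge\mu$.

The left annihilator of a simple Harish-Chandra bimodule $B$ is primitive, since it is the annihilator of any simple quotient of $B$ as a left module. As $\oW^\la_\mu$ has finitely many leaves, Ginzburg's theorem \cite[Theorem 2.1.1]{Gi1} says that the associated variety of a primitive ideal is the closure of a single leaf. With Proposition \ref{prop:length}, this proves (a).

If $\cV(B)=\oW^\nu_\mu$, then by Proposition \ref{prop:red} the reduction of $B$ along the path to $\nu$ is simple and finite-dimensional, say $\Hom_\C(L',L)$. By \eqref{eq:recover} and Proposition \ref{prop:red}(d), this reduction determines $B$. Every pair $(L,L')$ occurs by Proposition \ref{prop:exist}. The variety of $B(L,L')$ is $\oW^\nu_\mu$, because by Proposition \ref{prop:red}(b) it contains $\oW^\nu_\mu$ and no larger leaf closure. This proves (b).

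If $J$ is the left annihilator of $B_\dagger$, then that of $B$ is $Y_\mu\cap(D\otimes J)$ by \eqref{eq:recover}. We recover $J$ from this ideal by inverting $x$. So the left annihilator of $B(L,L')$ is an ideal $J(L)$ that depends only on $L$, and it determines $\nu$ and $L$. In the same way the right annihilator is $J(L')$. Finally, a primitive ideal $J\subset A$ is prime, so it is the annihilator of any simple sub-bimodule of $A/J$. Thus it has the form $J(L)$, and likewise for $A'$. This proves (c). \qed

\section{Proof of Theorem \ref{thmB}: The equivalence}\label{sec:B}

Throughout this section $\mu=0$, so $\la$ and $\la'$ lie in the root lattice. We use the filtration $\cF^0$. Let $\pi\colon Y\to A$ and $\pi'\colon Y\to A'$ be the quotient maps.

\subsection{The antipode}

We use Drinfeld's generators $x$ and $J(x)$ of $Y$, for $x\in\fg$ (cf.\ \cite{GNW}). They satisfy
\[
\tau_cJ(x)=J(x)+cx,\qquad \sS^{-1}J(x)=-J(x)-\tfrac{\sh}2x,\qquad \omega J(x)=J(\omega x).
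\]
Hence $\omega\sS^{-1}$ is the composite of $\tau_{\sh/2}$ and the automorphism induced by the Chevalley involution $-\omega$ of $\fg$. The latter differs from the diagram automorphism $*$ by an element of the adjoint group, and such elements preserve all two-sided ideals. Since $\omega$ preserves $\ker\pi'$, the map $\pi''=\pi'\sS^{-1}$ identifies $A'^{\mathrm{op}}$ with
\[
A''=Y^{\la''}_0(\bR''),\qquad\text{where }\la''=\la'^*,\quad\bR''=\bR'^\vee .
\]
So $A$-$A'$-bimodules are modules over the Noetherian domain $\fB=A''\otimes A$. By Theorem \ref{thm:KLLPW}, the map $(\pi''\otimes\pi\tau_{-k})\Delta$ induces a filtered embedding
\[
\varphi_k\colon\cA_k=Y^{\la''+\la}_0(\bR''\cdot\bR[-k])\longrightarrow\fB .
\]
The action $\ad_k$ is the pullback of this $\cA_k$-action by $\tau_k$, and $\tau_k$ identifies the algebra in Theorem \ref{thmB} with $\cA_k$. Put $A_k=\varphi_k(\cA_k)$. Then $B^{(k)}$ is the locally finite part of $B$ as an $A_k$-module. The heart of the proof is the following result, in which $\bR$ and $\bR''$ need not be integral.

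\begin{theorem}\label{thm:loc}
For each $k\in\Z$ there is an $A_{k+1}$-$A_k$-sub-bimodule $T_k\subset\fB$ containing $1$ and finitely generated as a right module, such that
\begin{enumerate}
\item[(a)] $\fB$ is the increasing union of the products $T_k^{(j)}=T_{k+j-1}\cdots T_k$;
\item[(b)] for $k\gg0$ there is an $A_k$-$A_{k+1}$-sub-bimodule $T_k^-\subset\fB$ with $T_k^-T_k=A_k$ and $T_kT_k^-=A_{k+1}$.
\end{enumerate}
In particular, $\fB$ is a flat right $A_k$-module for $k\gg0$.
\end{theorem}

\subsection{Translation bimodules}

All the $\cA_k$ lie in one algebra $\DD$, for a set $\Omega$ of type $\la''+\la$. Let $F''_S$ be the operator $F_S$ of \eqref{eq:mono} formed with $\bR''$ alone. Summing over subsets of type $\beta$, put
\[
X_\beta=\sum_SF''_S,\qquad X^-_\beta=\sum_S\ \prod_{b\notin S}R_b(w_b+k+1)\,E_S .
\]
In particular $X_0=1$, and $X^-_0$ is the polynomial $\gamma=\prod_{b\in\Omega}R_b(w_b+k+1)$. Define
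\[
\cT=\sum_\beta\cA_{k+1}X_\beta\cA_k,\qquad\cT^-=\sum_\beta\cA_kX_\beta^-\cA_{k+1}.
\]
Then
\begin{equation}\label{eq:context}
\cT^-\cT\subset\cA_k,\qquad\cT\cT^-\subset\cA_{k+1}.
\end{equation}
To see this, enlarge the gauge group by the copy of $\C^\times$ that scales the framing corresponding to $\bR$. This adds a variable $w_\infty$, which translates the roots of $\bR$, and a shift operator $d_\infty$. The resulting Coulomb branch algebra is graded by the power of $d_\infty$, and its degree zero part is $\cA_k$ with $k$ an indeterminate \cite[Section 3]{BFN1}. By \cite[Appendix A]{BFN2} it contains $X_\beta d_\infty$ and $X^-_\beta d_\infty^{-1}$, which are the monopole operators of the sets $S\cup\{\infty\}$. Specializing $k$ gives \eqref{eq:context}.

We need a criterion for an ideal to contain $1$.

\begin{lemma}\label{lem:move}
Let $J$ be a two-sided ideal in a truncation $\cA\subset\DD^\fS$. Suppose that for each $p\in\C^\Omega$ there are a sign $\sigma$, a subset $S\subset\Omega$, an element $\gamma_0\in\Gamma$, and $\fS$-invariant operators $X=\sum X_{S'}$ and $X'=\sum X'_{S'}$, summed over the subsets $S'$ of the same type as $S$, with $X_{S'}\in\C(w)d_{S'}^{\sigma}$ and $X'_{S'}\in\C(w)d_{S'}^{-\sigma}$, such that
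\begin{enumerate}
\item[(i)] $\Gamma X'\gamma_0\Gamma X\subset J$;
\item[(ii)] $p_a-p_b\notin\{0,\sigma\}$ whenever $a\in S$ and $b\notin S$ have the same colour;
\item[(iii)] the function $X'_SX_S$ is regular and nonzero at $p$, and $\gamma_0(p-\sigma e_S)\ne0$.
\end{enumerate}
Then $J=\cA$.
\end{lemma}
\begin{proof}
Let $\fm_p\subset\Gamma$ be the maximal ideal of $p$. We first show that $1\in J+\cA\fm_p$. Put $q=p-\sigma e_S$.

If $p-\sigma e_{S'}\in\fS q$, then $p$ has the same coloured multiset of coordinates on $S'$ as on $S$. (Work in the group ring of $\C$, which is a domain.) So $S'=S$ by (ii). In the same way $q+\sigma e_{S'}\in\fS p$ only for $S'=S$. For any $n$ we can therefore choose $g,g'\in\Gamma$ such that, to order $n$,
\begin{itemize}
\item $g$ equals $1$ at $q$, and vanishes at $p-\sigma e_{S'}$ for $S'\ne S$;
\item $g'$ equals $(X'_SX_S\,\gamma_0(w-\sigma e_S))^{-1}$ at $p$, and vanishes at $q+\sigma e_{S'}$ for $S'\ne S$.
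\end{itemize}
The prescribed germ at $p$ is invariant under the stabilizer of $p$, by (ii). Now
\[
y=g'X'\gamma_0gX-1=\sum_{S_1,S_2}X'_{S_1}X_{S_2}\cdot(\gamma_0g)(w-\sigma e_{S_2})\,g'(w-\sigma e_{S_2}+\sigma e_{S_1})-1 .
\]
This element of $\cA$ lies in a finitely generated right $\Gamma$-module $N=\bigoplus_\eta d^\eta\delta^{-1}\C[w]$, where the denominator $\delta\in\Gamma$ and the finite $\fS$-stable set of exponents do not depend on $n$. Its coordinates in $N$ vanish to order $n$ at $p$, and by invariance on all of $\fS p$. So $y$ lies in an arbitrarily high power $N\fm_p^l$ if $n$ is large. By the Artin--Rees lemma, $y\in(N\cap\cA)\fm_p$ for $n\gg0$. With (i), this gives $1\in J+\cA\fm_p$.

Suppose that $J\ne\cA$, and let $\mathfrak p\subset\Gamma$ be a minimal prime over $J\cap\Gamma$. The localization of the right $\Gamma$-module $\cA/J$ at $\mathfrak p$ is a nonzero module over an Artinian local ring. So its fibre at $\mathfrak p$ is nonzero, and since this fibre is generated by $1$ over $\cA$ and the residue field, the domain $\Gamma/\mathfrak p$ embeds in $\cA/(J+\cA\mathfrak p)$. Write this module as a countable increasing union of finitely generated $\Gamma$-submodules containing $1$. Each has a linear form with values in $\Gamma/\mathfrak p$ that is nonzero on $1$. As $\C$ is uncountable, there is a point $p$ of $\operatorname{Spec}\Gamma/\mathfrak p$ where none of these values vanishes. Then $1\notin J+\cA\fm_p$, a contradiction.
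\end{proof}

\begin{lemma}\label{lem:morita}\hfill
\begin{enumerate}
\item[(a)] For $k\gg0$, both inclusions in \eqref{eq:context} are equalities.
\item[(b)] If all the roots of $\bR$ and $\bR''$ are distinct modulo $\frac12\Z$, then $\cT=\cA_{k+1}\cA_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
From \eqref{eq:mono}, with $a\in S$ and $b\notin S$ in the fraction,
\begin{equation}\label{eq:EF}
E_SF''_S=\prod_{a\in S}R''_a(w_a)\cdot\frac{\prod_{a\sim b}(w_a-w_b-\frac12)}{\prod_{a\approx b}(w_a-w_b)(w_a-w_b-1)},
\end{equation}
and $F''_SE_S$ is obtained by substituting $w+e_S$ for $w$.

(a) Let $k$ be large. For every $p$ there is an interval $[t,t+2]$ that lies strictly between the real parts of the roots of $\bR[-k]$ and those of $\bR''$, and contains no $\operatorname{Re}p_a$. Let $S=\{a:\operatorname{Re}p_a<t\}$, of type $\beta$. Both products above, and $\prod_{b\notin S}R_b(w_b+k+1)$, are regular and nonzero at $p$. Apply Lemma \ref{lem:move} with $\gamma_0=1$, taking $(X,X')=(X_\beta,X^-_\beta)$ for the first inclusion and $(X_\beta^-,X_\beta)$ for the second.

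(b) Given $p$, let $S$ be the set of $a$ such that $p_a+k+1\in z-\frac12\Z_{\ge0}$ for some root $z$ of some $R_i$. Then $p_a-p_b\notin\frac12\Z_{\ge0}$ for $a\in S$ and $b\notin S$. Also $R''_a(p_a)R_a(p_a+k)\ne0$ for $a\in S$, by our assumption on the roots, and $\gamma(p-e_S)\ne0$. Take $\gamma_0=\gamma$, and let $X=\sum F_{S'}$ and $X'=\sum E_{S'}$ be the monopole operators of $\cA_k$. Here $E_SF_S$ is \eqref{eq:EF} multiplied by $\prod_{a\in S}R_a(w_a+k)$. So Lemma \ref{lem:move} gives $\cA_k\gamma\cA_k=\cA_k$. Hence $\cT=\cT\gamma\cA_k\subset\cT\cT^-\cA_k\subset\cA_{k+1}\cA_k$. The reverse inclusion holds because $1\in\cT$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:loc}}

\emph{Step 1: comparing $\varphi_k$ with $\varphi_{k+1}$.} Let $\mathcal E\subset\DD^\fS$ be the ring generated by $\Frac\Gamma$ and the images of the $E_i^{(r)}$. By Vandermonde's determinant, each $d_a^{-1}$ is a $\C(w)$-linear combination of these images. So $\C(w)\mathcal E$ is spanned by the monomials in the $d_a^{-1}$, and by Galois descent $\mathcal E$ is its ring of invariants. In particular $d_\Omega^{-1}\in\mathcal E$ and $\DD^\fS=\bigcup_n\mathcal E\,d_\Omega^n$. So the skew field $\mathcal K$ generated by $\Gamma$ and the $E_i^{(r)}$ contains $\DD^\fS$. It is therefore the fraction field of every $\cA_k$, and each $\varphi_k$ extends to a map $\mathcal K\to\Frac\fB$.

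Let $r\in A$ be the monopole operator of (Y2) that shifts all the variables of $A$ by $-1$; it is $E_S$ for the full set $S$. It has degree at most $\frac12(\la,\la)$. The formulas for $\Phi$ show that $r$ has level $1$ and highest weight $(R_i(u)/R_i(u-1))_i$. Put $\rho=1\otimes r\in\fB$ and $\chi_i=R_i(u+k+1)/R_i(u+k)$. By Lemma \ref{lem:compat}(c), for $y\in Y^\ge$ we have
\[
(\pi''\otimes\pi\tau_{-k-1})\Delta(y)\cdot\rho=\rho\cdot(\pi''\otimes\pi\tau_{-k})\Delta(m_\chi y).
\]
The image of $y$ in $\cA_{k+1}$ and the image of $m_\chi y$ in $\cA_k$ are the same element of $\DD$. These elements generate $\mathcal K$, so
\begin{equation}\label{eq:conj}
\varphi_{k+1}(y)\,\rho=\rho\,\varphi_k(y)\qquad\text{for all }y\in\mathcal K .
\end{equation}
Define subspaces of $\Frac\fB$ by
\[
T_k=\rho\,\varphi_k(\cT),\qquad T^-_k=\varphi_k(\cT^-)\,\rho^{-1}.
\]
By \eqref{eq:conj} they are bimodules as in the theorem, and $T_k$ is finitely generated on the right because $\gamma\cT\subset\cA_k$. For $k\gg0$, Lemma \ref{lem:morita}(a) gives the two equalities in (b).

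\medskip\noindent\emph{Step 2: $T_k\subset\fB$.} We have
\begin{equation}\label{eq:div}
\rho\varphi_k(X_\beta)\cdot\varphi_k(\gamma)=\varphi_{k+1}(X_\beta\gamma)\,\rho,\qquad
X_\beta\gamma=\sum_S\ \prod_{b\notin S}R_b(w_b+k+1)\,F_S ,
\end{equation}
where $F_S$ is formed with the parameters of $\cA_{k+1}$. So $\rho\varphi_k(X_\beta)\in\fB$ if and only if the element $\varphi_{k+1}(X_\beta\gamma)\rho$ of $\fB$ is right divisible by $\varphi_k(\gamma)$.

Let the roots of $\bR$ and $\bR''$ vary. The filtered pieces of $\fB$ form vector bundles over the parameter space, and both elements are sections. Right multiplication by $\varphi_k(\gamma)$ is injective on every fibre and raises degrees by a fixed amount. So divisibility is a closed condition. By Lemma \ref{lem:morita}(b) it holds on a Zariski dense set, where $T_k=A_{k+1}\rho A_k$. Hence it always holds.

\medskip\noindent\emph{Step 3: $1\in T_k$.} Take $\beta=\la$ in \eqref{eq:div}. The complement of $S$ then has type $\la''$, so by (Y2) the element $\varphi_{k+1}(X_\la\gamma)\rho$ has degree at most
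\[
(\la,\la'')+\tfrac12(\la,\la)+\tfrac12(\la,\la).
\]
On the other hand, $\varphi_k(\gamma)$ has degree exactly $(\la,\la''+\la)$. As $\gr\fB$ is a domain, the nonzero element $\rho\varphi_k(X_\la)$ of $\fB$ has degree zero, so it is a scalar. Thus $1\in T_k$. It follows that $T^-_k\subset T_k^-T_k\subset\fB$, which completes (b).

\medskip\noindent\emph{Step 4: exhaustion.} Let $U=\bigcup_jT_k^{(j)}$. If $y\in T_k^{(j)}$, then $A_l\,y\subset U$ for all $l\ge k+j$. For $x\in\fg$, the images of $x$ and $J(x)$ in $A_l$ are $x\otimes1+1\otimes x$ and $\Delta J(x)-l(1\otimes x)$. Using two values of $l$, we see that $U$ is stable under left multiplication by $\fg\otimes1$, $1\otimes\fg$ and $\Delta J(\fg)$. These elements generate $\fB$. Indeed, $\Delta J(x)\equiv J(x)\otimes1+1\otimes J(x)$ modulo $\fg\otimes\fg$, and commutators with $1\otimes\fg$ separate the two terms. As $1\in U$, we get $U=\fB$, proving (a).

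For $k\gg0$ each $T_k^{(j)}$ is an invertible bimodule by (b), hence projective. So $\fB$ is flat. \qed

\subsection{Completing the proof}

Let $B$ be any $A$-$A'$-bimodule. Since $T_k$ is finitely generated on the right and contains $1$, we have $B^{(k)}\subset T_kB^{(k)}\subset B^{(k+1)}$ for all $k$. By Theorem \ref{thm:loc}(a), a bimodule is integrable if and only if it is generated by a finite-dimensional $\ad_k$-submodule $V$, for some $k$.

Such a bimodule is a quotient of $P_k(V)$, by the identity $yb=\sum\ad_k(y_{(2)})(b)\,\tau_k(y_{(1)})$. So it is Harish-Chandra, by Lemma \ref{lem:P}(a). Conversely $\ad_k(y)(1\otimes v)=1\otimes yv$ in $P_k(V)$. By Proposition \ref{prop:exist}, each $B(L,L')$ is therefore contained in an integrable bimodule, and so is integrable. By Theorem \ref{thmA}, this covers all simple Harish-Chandra bimodules.

Now fix $k\gg0$, and let $\Loc V=\fB\otimes_{A_k}V$. This functor is exact. It takes finite-dimensional modules to integrable bimodules, and it is left adjoint to $B\mapsto B^{(k)}$.

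For any $B$, the multiplication map
\[
T_k^{(j)}\otimes_{A_k}B^{(k)}\longrightarrow B^{(k+j)}
\]
is bijective. Indeed, write $1=\sum t_qt_q^-$ with $t_q\in T_k^{(j)}$ and $t_q^-\in T_k^-\cdots T^-_{k+j-1}$. The latter bimodule is invertible, hence finitely generated, so it maps $B^{(k+j)}$ into $B^{(k)}$. The inverse of multiplication is then $b\mapsto\sum t_q\otimes t_q^-b$. Passing to the limit in $j$, we obtain
\begin{equation}\label{eq:counit}
\Loc(B^{(k)})\xrightarrow{\ \sim\ }B\qquad\text{for every integrable }B .
\end{equation}

Next we show that $\Loc$ kills no finite-dimensional simple module. If $B$ is simple and integrable, and $V\subset B^{(k)}$ is a simple submodule, then $\Loc V\cong B$ by \eqref{eq:counit} and exactness. So by Theorem \ref{thmA}, the number of simple $V$ with $\Loc V\ne0$ is at least
\[
\sum_\nu[V(\bR):V_\nu]\,[V(\bR'):V_\nu].
\]
By (H2) and (H3), the number of all finite-dimensional simple $\cA_k$-modules is the dimension of $(V(\bR'')\otimes V(\bR))^\fg$. This is the same number, because the diagram automorphism and a translation identify $\Irr_{\nu^*}(\bR'')$ with $\Irr_\nu(\bR')$.

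Thus $\Loc$ is exact and faithful on locally finite modules. For finite-dimensional $V$, the unit $V\to(\Loc V)^{(k)}$ becomes an isomorphism after applying $\Loc$, by \eqref{eq:counit}. So it is an isomorphism. If $B$ is integrable, it is generated by a finite-dimensional submodule $V\subset B^{(k)}$. Then $\Loc(B^{(k)}/V)=0$, so $B^{(k)}=V$ is finite-dimensional. This establishes the equivalence.

Finally, the $Y$-module $B(L,L')^{(k)}$ is simple. Its highest weight vector is a semi-invariant of level $k$ with the same highest weight, by \eqref{eq:est}. By Lemma \ref{lem:line}, this highest weight is $\chi_k$. \qed

\section{Proof of Corollary \ref{corC}: The case of $\mathfrak{gl}_N$}\label{sec:C}

Let $\fg=\mathfrak{sl}_N$. We use the standard Hopf embedding of $Y$ into the Yangian of $\mathfrak{gl}_N$, where $\Delta t_{ij}(u)=\sum_at_{ia}(u)\otimes t_{aj}(u)$ and $\tau_c\,t_{ij}(u)=t_{ij}(u-c)$. Compose the evaluation map $t_{ij}(u)\mapsto\delta_{ij}+e_{ij}u^{-1}$ with the two central characters. By \cite{BK} and \cite[Theorem 4.3]{WWY}, the resulting quotients of $Y$ are truncations $Y_0^\la(\bR)$ and $Y^\la_0(\bR')$ with $\{\la,\la^*\}=\{N\varpi_1,N\varpi_{N-1}\}$. After a common translation, $\bR$ and $\bR'$ are integral. By the same theorem, the algebra $Y_0^{\la+\la^*}(\bR\cdot\bR'^\vee[k])$ is a central quotient of a parabolic W-algebra for $\mathfrak{gl}_{N^2}$, with nilpotent of type $(N^N)$.

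Integrable bimodules are Harish-Chandra in the classical sense, since $\ad_k$ restricts to the adjoint action of $\fg$. It remains to prove the converse.

Let $B$ be a classical Harish-Chandra bimodule with the given central characters. Its adjoint weights are integral. For a $\mathfrak{gl}_N$-module $N$, let $N_{\ge-k}$ be the sum of the isotypic components whose highest weight $\nu$ has $\nu_N\ge-k$. The space $B_{\ge-k}$ is finite-dimensional, because $\sum\nu_p$ is fixed and multiplicities are finite. These spaces exhaust $B$, so it suffices to show that $B_{\geq -k}$ is stable under $\ad_k$.

Let $\mathsf E$ be the matrix with entries $\mathsf E_{ja}=e_{aj}$. Up to a scalar series, the transposed matrix of the $\ad_k(t_{ij}(u))\,b$ is
\[
(u+\mathsf E)\,b\,(u-k+\mathsf E)^{-1}=b+\big([\mathsf E,b]+kb\big)(u-k+\mathsf E)^{-1}.
\]
View the rows as elements of $B\otimes(\C^N)^*$. Row $j$ of $[\mathsf E,b]+kb$ is $(k-\mathsf C)(b\otimes e_j^*)$, where $\mathsf C=\sum e_{ac}\otimes e_{ca}$. On the summand of $V_\nu\otimes(\C^N)^*$ obtained by lowering $\nu_p$, the operator $k-\mathsf C$ is the scalar $k+\nu_p+N-p$. It vanishes when $p=N$ and $\nu_N=-k$. So for $b\in B_{\ge-k}$, this row lies in $(B\otimes(\C^N)^*)_{\ge-k}$.

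Right multiplication by $\mathsf E$ is equivariant, so it preserves this subspace. Taking an entry of a row is a contraction with $\C^N$, and tensoring with $\C^N$ cannot lower $\nu_N$. Hence all the entries lie in $B_{\ge-k}$. So $B$ is integrable, and Theorem \ref{thmB} gives the corollary. \qed

\end{document}
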